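\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb}
\newcommand{\tww}{\operatorname{tww}}

\title{Twin-width two is NP-complete}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\begin{document}
\maketitle

\begin{abstract}
Graphs of twin-width at most $1$ can be recognised in linear time, and recognising graphs of twin-width at most $4$ is NP-complete. We complete this classification and prove the following:
\begin{itemize}
\item Deciding whether a graph has twin-width at most $2$ is NP-complete.
\item The same holds for twin-width at most $d$, for every fixed $d\ge2$. Unless $\mathrm{P}=\mathrm{NP}$, the tractable values are therefore exactly $0$ and $1$.
\item For every $\varepsilon>0$, it is NP-hard to approximate the twin-width of an $N$-vertex graph within a factor $2^{(\log N)^{1-\varepsilon}}$, and in particular within any constant factor.
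\end{itemize}
\end{abstract}

\section{Introduction}

Twin-width, due to Bonnet, Kim, Thomass\'e, and Watrigant~\cite{tww1}, measures how far a graph is from being reducible to one vertex by identifying twins. One starts from the partition of the vertices into singletons and merges two parts at a time. Two parts are joined by a \emph{red edge} when there is both an edge and a non-edge between them. The process is a \emph{$d$-sequence} if no part ever has more than $d$ red edges, and the twin-width is the least $d$ for which a $d$-sequence exists.

Most algorithms for graphs of bounded twin-width, starting with FO model-checking~\cite{tww1}, take such a sequence as part of their input. This paper determines the values of $d$ for which its existence can be decided efficiently.

\paragraph*{Previous results on recognition}

The graphs of twin-width $0$ are the cographs, which are recognised in linear time~\cite{CPS}. For twin-width at most $1$, Bonnet, Kim, Reinald, Thomass\'e, and Watrigant~\cite{kernels} gave a polynomial-time algorithm. Ahn, Jacob, K\"ohler, Paul, Reinald, and Wiederrecht~\cite{one} then showed that these graphs are permutation graphs, and recognised them in linear time.

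On the negative side, Berg\'e, Bonnet, and D\'epr\'es~\cite{BBD} proved NP-completeness for $d=4$ and asked about $d=2$ and $d=3$. Both cases are recorded as open in~\cite{one} and, more recently, in~\cite{HLPR,DGGGW}. The theorem of~\cite{BBD} also excludes approximation ratios below $5/4$, and we know of no better bound. For treewidth, constant ratios were recently excluded by Bonnet~\cite{Bonnet}.

Several structural results made $d=2$ look tractable. Graphs of twin-width at most $2$ have bounded treewidth when they are sparse~\cite{sparse}, and bounded rank-width when they are stable~\cite{HLPR}. Bonnet and Chang~\cite{BC} proved that they always have mim-width at most $8$.

\paragraph*{Our results}

We show that recognising graphs of twin-width at most $2$ is NP-complete (Theorem~\ref{thm:two}). A reduction from width $d$ to width $d+1$ extends this to every $d\ge2$. Together with the algorithms of~\cite{CPS,one}, this gives a dichotomy: recognition takes linear time for $d\le1$ and is NP-complete for all other $d$ (Theorem~\ref{thm:dichotomy}). It also follows that the $2$-sequences required by the algorithms of~\cite{BC} cannot be found in polynomial time, unless $\mathrm{P}=\mathrm{NP}$.

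The reduction for $d=2$ is from \textsc{Sat}. A variable is represented by the $m$-th power of a path. Like all unit interval graphs, this graph has twin-width at most $2$~\cite{tww3}. One contracts it by choosing pairs of consecutive vertices, spaced $m$ or $m+1$ apart, and growing them into intervals. We force the first and last pairs to be at distance $m(m+1)$. Then all spacings are $m$ or all are $m+1$, and this is the truth value. The intervals grow in waves that cross the gadget from one end to the other, and changing the truth value reverses every wave. We arrange the gadgets in a cycle so that, for a falsified clause, each gadget has a wave that waits for a wave of the previous gadget.

A separate and shorter reduction shows that twin-width is NP-hard to approximate within a factor $2^{(\log N)^{1-\varepsilon}}$ (Theorem~\ref{thm:approx}).

Two ideas come from~\cite{BBD}: confining contractions to prescribed sets, and simulating a monotone circuit by dependencies between contractions. Our gadgets for both are different.

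\paragraph*{Perspectives}

Our hard instances are not permutation graphs, so the question of~\cite{one} on computing the twin-width of permutation graphs remains open. The gap in Theorem~\ref{thm:approx} occurs at polynomially large widths. It does not exclude an FPT algorithm that finds an $f(d)$-sequence of any graph of twin-width $d$.

\paragraph*{Organisation}

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:rings} shows how to confine contractions to prescribed sets. Section~\ref{sec:two} treats twin-width $2$, and Section~\ref{sec:larger} treats larger widths. Section~\ref{sec:approx} is about approximation.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $[a,b]$ for the set of integers from $a$ to $b$, and $[k]$ for $[1,k]$. For a finite non-empty set $X$ of integers, $y+X$ is its translate by $y$, and its \emph{span} is $\max X-\min X$.

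A vertex $w\notin X$ \emph{splits} a vertex set $X$, or is a \emph{splitter} of $X$, if it has both a neighbour and a non-neighbour in $X$. Two parts of a partition of $V(G)$ are \emph{red neighbours} if there is both an edge and a non-edge between them. Equivalently, one of them contains a splitter of the other. A part is \emph{trivial} if it is a singleton.

A \emph{partial $d$-sequence} is a sequence $\mathcal P_0,\mathcal P_1,\dots$ of partitions of $V(G)$ in which $\mathcal P_0$ consists of singletons, each further partition arises from the previous one by merging two parts, and every part has at most $d$ red neighbours. We call $\mathcal P_\theta$ the partition at \emph{time} $\theta$. A \emph{$d$-sequence} is one that ends with a single part, and $\tww(G)$ is the least $d$ for which $G$ has a $d$-sequence.

Red neighbours remain red neighbours until they are merged with each other. Any two sets that occur as parts are disjoint or nested. Restricting a partial $d$-sequence to an induced subgraph, and deleting repetitions, gives a partial $d$-sequence. The definitions also give the following.

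\begin{observation}\label{obs:few}
If $u$ and $v$ lie in the same part at some time of a partial $d$-sequence, then the splitters of $\{u,v\}$ meet at most $d+1$ parts at that time.
\end{observation}

A sequence $u_0,\dots,u_h$ of distinct vertices is \emph{alternating} if, for all $a<b$, the vertices $u_a$ and $u_b$ are adjacent exactly when $b$ is odd.

\begin{observation}\label{obs:alt}
Suppose that $X$ contains at least two vertices of an alternating sequence, and that no vertex of the sequence splits $X$. Then $X$ meets the sequence in an initial segment.
\end{observation}

\begin{proof}
Let $u_b$ be the last vertex of the sequence in $X$. For $a<b-1$, the vertex $u_{b-1}$ splits $\{u_a,u_b\}$, so $u_{b-1}\in X$. Every $u_a$ with $a<b-1$ splits $\{u_{b-1},u_b\}$, so it lies in $X$ as well.
\end{proof}

\section{Rings}\label{sec:rings}

A \emph{ring} of $G$ is a partition $(B_1,\dots,B_k)$ of $V(G)$ into $k\ge5$ non-empty \emph{bags}, such that every edge lies inside a bag or joins two consecutive bags. Indices are taken modulo $k$. The ring is \emph{collapsible} if some partial $2$-sequence ends with the partition into bags. In this section, we reduce collapsibility to the recognition of twin-width at most $2$.

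\begin{lemma}\label{lem:ring}
Given a graph $G$ and a ring of $G$, one can construct in polynomial time a graph $G^*$ such that $\tww(G^*)\le2$ if and only if the ring is collapsible.
\end{lemma}

\begin{proof}
For $j\in[k]$, add a set $T_j=\{t_{j,h}:h\in[10k]\}$ of new vertices. The \emph{height} of $t_{j,h}$ is $h$, and vertices of $G$ have height $0$. Call $S_j=B_j\cup T_j$ a \emph{layer}. Order the vertices by increasing height, and the new vertices of equal height by increasing $j$. Among its predecessors, make $t_{j,h}$ adjacent precisely to those in $S_{j-1}$ and, if $h$ is odd, those in $S_j$. This defines $G^*$, and the layers form a ring of $G^*$.

Suppose that the ring of $G$ is collapsible. Contract $G$ to its bags, and then add the new vertices in order, each to the part containing its bag. A new vertex never splits a set of its predecessors contained in one layer. Hence, once the bags are formed, red edges only join the parts containing consecutive bags. We reach the partition into layers, and finish by merging consecutive parts of this cycle.

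Conversely, take a $2$-sequence of $G^*$, and let $\mathcal P$ be its last partition in which every part lies inside a layer. It suffices to show that each bag lies in one part of $\mathcal P$, as we may then restrict the sequence to $G$.

\begin{claim}\label{cl:tail}
If $X\in\mathcal P$ contains $r\ge2$ vertices of $T_j$, then $B_j\subseteq X$, and some part of $\mathcal P$ contains at least $r-1$ vertices of $T_{j+1}$.
\end{claim}

\begin{claimproof}
Between the first and the last vertex of $X\cap T_j$, there are at least $r-1$ vertices of $T_{j-1}$ and at least $r-1$ vertices of $T_{j+1}$. All of them split $X$. So $X$ has exactly one red neighbour in each adjacent layer, and no splitter in $S_j$. The red neighbour in $S_{j+1}$ contains the required vertices. For every $b\in B_j$, the sequence $b,t_{j,1},t_{j,2},\dots$ is alternating, so $b\in X$ by Observation~\ref{obs:alt}.
\end{claimproof}

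The merge following $\mathcal P$ puts some $u\in S_j$ and $v\in S_l$ with $l\ne j$ into the same part. Since $k\ge5$, we may assume $l\notin\{j-2,j-1\}$, after exchanging $u$ and $v$ if necessary. Let $a$ be the height of $u$.

Every $t_{j-1,h}$ with $h<a$ is adjacent to $u$ and not to $v$. As $h$ runs over $[a+1,10k]$, the adjacency of $t_{j,h}$ to $u$ alternates, while its adjacency to $v$ changes at most once. The number of new vertices that split $\{u,v\}$ is therefore at least
\[
\max(a-1,0)+\lfloor(10k-a)/2\rfloor-1\ \ge\ 5k-2\ >\ 4k .
\]
By Observation~\ref{obs:few}, they meet at most three parts after the merge, and so at most four parts of $\mathcal P$. Thus some part of $\mathcal P$ contains $k+1$ vertices of one of the sets $T_1,\dots,T_k$. Applying Claim~\ref{cl:tail} successively around the ring shows that every bag lies in one part.
\end{proof}

\section{Twin-width two}\label{sec:two}

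In this section, we prove the following theorem.

\begin{theorem}\label{thm:two}
Deciding whether a graph has twin-width at most $2$ is NP-complete.
\end{theorem}

A $2$-sequence certifies membership in NP. By Lemma~\ref{lem:ring}, it remains to construct from a CNF formula a ring that is collapsible if and only if the formula is satisfiable.

\subsection{The construction}

We may assume that no clause contains both a variable and its negation. Add two fresh variables, and let $x_1,\dots,x_n$, with $n\ge3$, be all the variables. Number the original clauses $F_4,\dots,F_{M-2}$, and add the clauses
\[
F_2=F_{M-1}=x_1\vee\dots\vee x_n,\qquad F_3=F_M=\neg x_1\vee\dots\vee\neg x_n .
\]
Satisfiability is unchanged, since the fresh variables can be given opposite values. The ring will be $(C_1,H_1,\dots,C_n,H_n)$, with indices modulo $n$. We call $C_i$ a \emph{clock} and $H_i$ a \emph{switch}.

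The clock $C_i$ is an alternating sequence $c_{i,0},\dots,c_{i,M}$. The notation for a switch depends on $i$. When $i$ is fixed, we omit it, and write $H=H_i$, $C=C_i$, $C'=C_{i+1}$, $c_s=c_{i,s}$, and $c'_s=c_{i+1,s}$. Let
\[
U=\{s\in[2,M]:x_i\notin F_s\},\qquad D=\{s\in[2,M]:\neg x_i\notin F_s\},
\]
so that $U\cup D=[2,M]$. Put
\[
A=[-|D|,|U|+1],\qquad m=|A|\ge6,\qquad K=m(m+1),\qquad Z=K+A .
\]
Each $v\in A$ gets a \emph{label} $\ell(v)$, which is also the label of $K+v\in Z$. We set $\ell(0)=0$ and $\ell(1)=1$. The labels $\ell(2)<\ell(3)<\cdots$ enumerate $U$, and the labels $\ell(-1)<\ell(-2)<\cdots$ enumerate $D$. In particular,
\[
\ell(-1)=2,\qquad \ell(2)=3,\qquad \ell(\min A)=M-1,\qquad \ell(\max A)=M .
\]
Every $s\in[0,M]$ is the label of one or two vertices of $A$. In the latter case, the two vertices differ by at least $3$. The set $A_s=\{v\in A:\ell(v)\le s\}$ is an interval.

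The switch $H$ is a private copy of $[\min A,\max Z]$, in which distinct vertices are adjacent if they differ by at most $m$. Its only edges to other bags are the following, for $v\in A$:
\[
v\text{ is adjacent to }c_s\iff s\le\ell(v),\qquad
K+v\text{ is adjacent to }c'_s\iff s\ge\ell(v).
\]
Each switch has $O(M^2)$ vertices, so the construction takes polynomial time.

We will often use that, for a set $X\subseteq H$ of span at most $m$, the splitters of $X$ in $H$ are exactly the vertices of $H$ in
\begin{equation}\label{eq:split}
[\min X-m,\ \max X-m-1]\ \cup\ [\min X+m+1,\ \max X+m].
\end{equation}

Given a truth value for $x_i$, let $\delta=m+1$ if it is true and $\delta=m$ if it is false. Let $J=K/\delta$. A vertex $v\in A\setminus\{0,1\}$ is \emph{forward} if $\delta=m+1$ and $v\ge2$, or if $\delta=m$ and $v\le-1$. Otherwise it is \emph{backward}. The definitions of $U$ and $D$ give the following.

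\begin{observation}\label{obs:forward}
For $s\in[2,M]$, the set $A$ has a forward vertex of label $s$ if and only if the value of $x_i$ does not satisfy $F_s$.
\end{observation}

\subsection{From an assignment to a sequence}

\begin{lemma}\label{lem:complete}
If the formula is satisfiable, then the ring is collapsible.
\end{lemma}

\begin{proof}
Fix a satisfying assignment. We use partitions whose non-trivial parts, called \emph{cores}, are as follows. The clock $C_i$ has one core $\{c_{i,0},\dots,c_{i,s_i}\}$. The switch $H_i$ has cores $j\delta+I_j$ for $j\in[0,J]$, where $I_j$ is an interval with $\{0,1\}\subseteq I_j\subseteq A$. The cores are arranged cyclically along the ring. Suppose that, for every $i$:
\begin{enumerate}[(i)]
\item $A_{s_i-1}\subseteq I_0\subseteq A_{s_i}$ and $A_{s_{i+1}}\subseteq I_J\subseteq A_{s_{i+1}+1}$;
\item the minima of any two consecutive cores of $H_i$ differ by $m$ or $m+1$, and so do their maxima.
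\end{enumerate}
Then every splitter of a core lies in the previous or the next core. This follows from (i) for the edges between bags, and from (ii) and \eqref{eq:split} for the edges inside a switch. The core of a clock has no splitter in its own clock. Hence every part has at most two red neighbours.

\emph{Stage $s$} is the partition in which all $s_i$ equal $s$ and all intervals $I_j$ equal $A_s$. The cores of stage $1$ are pairs, and each has exactly two splitters, one in each neighbouring pair. We can therefore create them in any order.

We now pass from stage $s-1$ to stage $s$, for $s\in[2,M]$. The \emph{wave} of a vertex $v\in A$ of label $s$ adds $j\delta+v$ to the $j$-th core, for each $j\in[0,J]$. It does so in increasing order of $j$ if $v$ is forward, and in decreasing order if $v$ is backward. In both cases, the wave preserves (ii): at its front, one difference changes from $\delta$ to the other element of $\{m,m+1\}$.

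Choose $i$ such that the value of $x_i$ satisfies $F_s$. By Observation~\ref{obs:forward}, there is only one vertex of label $s$ in the set $A$ of $H_i$, and it is backward. Proceed as follows.
\begin{enumerate}
\item Run its wave in $H_i$, except for the last step $j=0$.
\item For $l=i+1,i+2,\dots,i-1$ in turn, add $c_{l,s}$ to the core of $C_l$, and then run the one or two waves of label $s$ in $H_l$.
\item Add $c_{i,s}$ to the core of $C_i$, and then finish the wave in $H_i$.
\end{enumerate}
Each $c_{l,s}$ is added after the last core of $H_{l-1}$ has received all its vertices of label $s$, and before the first core of $H_l$ receives any. So (i) holds throughout.

At stage $M$, each clock is a single part. If $\delta=m$, the cores partition $H$. If $\delta=m+1$, one vertex remains between any two consecutive cores. We add it to the core on its left, working from left to right. This preserves (ii), keeps all spans at most $m$, and keeps $A$ and $Z$ inside the first and last cores. So splitters still lie in neighbouring cores.

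Now every switch is partitioned into intervals of at least $m$ vertices, and edges between parts only join consecutive cores. Merging consecutive cores of a switch preserves this property, and leads to the partition into bags.
\end{proof}

\subsection{The structure of the parts}

For the rest of the section, fix a partial $2$-sequence that ends with the partition into bags. Every part then lies inside a bag.

A splitter of $X\subseteq C_i$ is a \emph{left} splitter if it lies in $H_{i-1}$, and a \emph{right} splitter if it lies in $H_i$. A splitter of $X\subseteq H$ is a \emph{left} splitter if it lies in $C$ or is smaller than $\min X$. It is a \emph{right} splitter if it lies in $C'$ or is larger than $\max X$.

\begin{lemma}\label{lem:clock}
Every non-trivial part of a clock is an initial segment of that clock, and has exactly one red neighbour in each adjacent switch.
\end{lemma}

\begin{proof}
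For $a<b$, the pair $\{c_{i,a},c_{i,b}\}$ is split by a vertex of label $a$ in $H_i$ and by a vertex of label $b$ in $H_{i-1}$. So a non-trivial part of $C_i$ has a red neighbour in each of these switches, and hence no splitter in $C_i$. Observation~\ref{obs:alt} applies.
\end{proof}

Thus a clock has at most one non-trivial part, which we call its \emph{core}. The core starts as $\{c_{i,0},c_{i,1}\}$, and the other vertices join it one by one, in order.

A \emph{tie} is a pair of vertices with the same label, both in $A$ or both in $Z$.

\begin{observation}\label{obs:ends}
Let $X\subseteq H$ have at least two vertices and not be a tie. If $X$ meets $A$, then it has a splitter in $C$, and otherwise $\min X-m$ is a left splitter. If $X$ meets $Z$, then it has a splitter in $C'$, and otherwise $\max X+m$ is a right splitter.
\end{observation}

Indeed, $c_0$ splits every set that meets both $A$ and $H\setminus A$, and $c'_M$ splits every set that meets both $Z$ and $H\setminus Z$. A subset of $A$ or of $Z$ with two different labels is also split by the adjacent clock. Below, arguments by symmetry reverse the order of $H$. They only use Observation~\ref{obs:ends} and the fact that a tie has span between $3$ and $m-1$.

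\begin{lemma}\label{lem:sides}
At any time, the following hold for every non-trivial part $X$.
\begin{enumerate}[(a)]
\item $X$ has left and right splitters. The left ones lie in a single part $L(X)$, and the right ones lie in a single part $R(X)\ne L(X)$. These are the two red neighbours of $X$.
\item If $R(X)$ is non-trivial, then $L(R(X))=X$. If $L(X)$ is non-trivial, then $R(L(X))=X$.
\item $X$ is not a tie.
\item If $X\subseteq H$, then $X$ contains every $g$ with $\min X<g<\max X$ that differs by less than $m$ from both $\min X$ and $\max X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For clocks, (a) follows from Lemma~\ref{lem:clock} and its proof. We next prove (a) for the parts of $H$ that are not ties. Suppose that it fails, and choose such a counterexample $X$ of largest span. By Observation~\ref{obs:ends}, $X$ has left and right splitters. As $X$ has at most two red neighbours, some part $Y$ must contain one of each kind. Then $Y\subseteq H$, $\min Y<\min X$, and $\max Y>\max X$. Since $Y$ contains a splitter of $X$, its span exceeds $m$, so it is not a tie. Hence $Y$ satisfies (a). But $X$ is a red neighbour of $Y$ that contains neither a left nor a right splitter of $Y$, a contradiction.

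Now let $X$ be any non-trivial part, and let $Y$ be a non-trivial part that is not a tie and contains a right splitter of $X$. Either $Y$ lies in the bag following that of $X$, or both lie in one switch and $\max Y>\max X$. So $X$ contains no right splitter of $Y$, and therefore $X=L(Y)$. Together with its mirror image, this proves (b) once (c) is known.

\begin{claim}\label{cl:fill}
Let $X\subseteq H$ be a non-trivial part, and let $g<\min X+m$. Suppose that $g+m$ and some larger vertex $y$ of $H$ are right splitters of $X$, and lie in a common part $Y$ that is not a tie. Then $g\in X$.
\end{claim}

\begin{claimproof}
We have $L(Y)=X\subseteq H$. By Observation~\ref{obs:ends}, $Y$ misses $A$ and $\min Y-m\in X$. Hence $\min Y\ge\min X+m>g$, and $g\ge\min Y-m$ is a vertex of $H$. As $g$ is adjacent to $g+m$ and not to $y$, it is a left splitter of $Y$. So $g\in X$.
\end{claimproof}

For (c), suppose by symmetry that a tie $X=\{u,v\}\subseteq A$ with $u<v$ is a part. Its right splitters form the interval $[u+m+1,v+m]$, which has at least three vertices and misses $A\cup Z$. Two of them, say $g+m<y$, lie in the same part, and this part is not a tie. Since $u<g<v$, this contradicts Claim~\ref{cl:fill}.

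For (d), we may assume by symmetry that $g+m+1\in H$. Both $g+m$ and $g+m+1$ are larger than $\max X$, adjacent to $\max X$, and not adjacent to $\min X$. They thus lie in $R(X)$, and Claim~\ref{cl:fill} gives $g\in X$.
\end{proof}

\begin{corollary}\label{cor:parts}
Let $X\subseteq H$ be a non-trivial part at some time.
\begin{enumerate}[(a)]
\item If $X$ has span at most $m$, then it is an interval.
\item $X$ is not of the form $\{y,y+1,y+m+1\}$ or $\{y-m,y,y+1\}$.
\item If $X$ has a trivial red neighbour $\{w\}\subseteq H$, then $X=\{y,y+1\}$ and $w\in\{y-m,y+m+1\}$ for some $y$.
\item If $X$ meets both $A$ and $Z$, then $X=H$.
\end{enumerate}
\end{corollary}

\begin{proof}
Items (a) and (b) follow from Lemma~\ref{lem:sides}(d); for (b), take $g=y+2$ and $g=y-1$, respectively.

For (c), suppose by symmetry that $L(X)=\{w\}$. By Observation~\ref{obs:ends}, $X$ misses $A$ and $w=\min X-m$. The vertex $w+1$ does not split $X$, so $\max X=\min X+1$.

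For (d), both red neighbours of $X$ lie in clocks, so $X$ has no splitter in $H$. No vertex of $H$ has neighbours in both $A$ and $Z$. Hence no vertex of $H\setminus X$ has a neighbour in $X$, and $X=H$ since $H$ is connected.
\end{proof}

\subsection{From a sequence to an assignment}

A \emph{seed} is a set $\{y,y+1\}\subseteq H$ that is a part at some time. Since parts are disjoint or nested, a non-trivial part that meets a seed contains it. The seeds will determine the truth value.

\begin{lemma}\label{lem:seeds}
For every switch $H$, there is $\delta\in\{m,m+1\}$ such that $\{j\delta,j\delta+1\}$ is a seed for all $j\in[0,K/\delta]$.
\end{lemma}

\begin{proof}
Consider the pair created by the first merge in $H$. By Corollary~\ref{cor:parts}(d), it misses $A$ or $Z$, and so it has a splitter in $H$. This splitter is a trivial part, so the pair is a seed by Corollary~\ref{cor:parts}(c).

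\begin{claim}\label{cl:next}
If a seed $S=\{y,y+1\}$ misses $Z$, then $y+m+1$ belongs to a seed. Symmetrically, if $S$ misses $A$, then $y-m$ belongs to a seed.
\end{claim}

\begin{claimproof}
The vertex $w=y+m+1$ is a right splitter of $S$. Let $\theta$ be the time at which $S$ is created, and let $Y=R(S)$ be the part containing $w$ at that time.

Suppose that $Y$ is non-trivial. Then $L(Y)=S$, so the left splitters of $Y$ lie in $S$. At time $\theta-1$, the set $Y$ is already a part, and $L(Y)$ is $\{y\}$ or $\{y+1\}$. By Corollary~\ref{cor:parts}(c), $Y$ is a seed.

Otherwise, $\{w\}$ is merged with some part $W$ at a time $\theta'>\theta$. At time $\theta'-1$, the part containing $S$ has the trivial red neighbour $\{w\}$. By Corollary~\ref{cor:parts}(c), this part is still $S$.

We show that $W$ is trivial. Suppose not. Then $W$ is not a red neighbour of $\{w\}$, by Corollary~\ref{cor:parts}(c) and (b). In particular, $W\ne S$. The parts $L(W)$, $R(W)$, and $S$ all become red neighbours of $W\cup\{w\}$, so $S\in\{L(W),R(W)\}$. Thus $W$ is a red neighbour of $S$ other than $R(S)=\{w\}$, that is, $W=L(S)$. But then $L(S)=R(S)$ at time $\theta'$, contrary to Lemma~\ref{lem:sides}(a).

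So $Y'=W\cup\{w\}$ is a pair. At time $\theta'$, we have $L(Y')=S$, and hence $Y'$ misses $A$. If its span were at least $2$, then $\min Y'-m$ and $\min Y'-m+1$ would both lie in $S$. This would give $\min Y'=y+m$ and $Y'=\{y+m,w\}$, which has span $1$. Hence $Y'$ is a seed.
\end{claimproof}

\begin{claim}\label{cl:ends}
A seed that meets $A$ equals $\{0,1\}$. A seed that meets $Z$ equals $\{K,K+1\}$.
\end{claim}

\begin{claimproof}
Let $S$ be a seed, created at time $\theta$. We first show that no vertex $c$ of index at least $2$ in $C$ or $C'$ splits $S$. Suppose that $c$ does, and let $\theta'$ be the time at which $c$ joins the core of its clock.

If $\theta'<\theta$, then $S$ is a red neighbour of the core at time $\theta$, and so contains all splitters of the core in $H$. The core has at least three vertices, so there are at least two such splitters. They lie in different parts at time $\theta-1$, contrary to Lemma~\ref{lem:clock}.

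If $\theta'>\theta$, then at time $\theta'-1$ the part $X\supseteq S$ is a red neighbour of $\{c\}$. By Lemma~\ref{lem:sides}(a), it has no other red neighbour in that clock. The core already exists, and so it has a red neighbour $X'\ne X$ in $H$. At time $\theta'$, both $X$ and $X'$ are red neighbours of the core, again contrary to Lemma~\ref{lem:clock}.

Now suppose that $S$ meets $A$, and let $s$ be the largest label in $S\cap A$. Then $c_s$ splits $S$, so $s\le1$. As $-1,2\in A$, we get $S=\{0,1\}$.

Suppose that $S$ meets $Z$. Since $c'_M$ does not split $S$, we have $S\subseteq Z$. If $s$ is the larger label in $S$, then $c'_{s-1}$ splits $S$, so $s\le2$. This leaves $\{K,K+1\}$ and $\{K-1,K\}$. The latter is split by both $c'_0$ and $c'_1$. If it were $S$, then at time $\theta$ these two vertices would lie in the core $R(S)$. The left splitter $K+1$ of this core would then lie in $L(R(S))=S$, which is false.
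\end{claimproof}

Starting from any seed and applying Claim~\ref{cl:next} to the left, we reach a seed that meets $A$, namely $\{0,1\}$. Applying the claim to the right from $\{0,1\}$, we reach $\{K,K+1\}$. Each step moves the seed by $m$ or $m+1$. Let $b$ be the number of steps of length $m+1$. As the lengths add up to $m(m+1)$, the number $b$ is divisible by $m$ and is at most $m$. So $b=0$ or $b=m$, and in both cases all steps have the same length.
\end{proof}

Fix such a $\delta$ for each switch $H_i$, and make $x_i$ true if $\delta=m+1$ and false if $\delta=m$. This agrees with our earlier definition of $\delta$, and determines the forward and backward vertices.

\begin{lemma}\label{lem:wave}
Let $v\in A\setminus\{0,1\}$ and $j\in[0,J]$. Suppose that, at some time, all parts of $H$ have span at most $m$, and one of them contains $j\delta+\{0,1,v\}$. If $v$ is forward, then $c_{\ell(v)}$ is in the core of $C$ at that time. If $v$ is backward, then $c'_{\ell(v)-1}$ is in the core of $C'$ at that time.
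\end{lemma}

\begin{proof}
Let $X$ be the part in question. Suppose that $v$ is forward and $j\ge1$. By \eqref{eq:split}, the left splitters of $X$ include $(j-1)\delta+\{1,v\}$ if $\delta=m+1$, and $(j-1)\delta+\{0,v\}$ if $\delta=m$. So $L(X)$ is non-trivial and meets the seed $(j-1)\delta+\{0,1\}$. It therefore contains $(j-1)\delta+\{0,1,v\}$. By induction, some part contains $\{0,1,v\}$. The distinct vertices $c_1$ and $c_{\ell(v)}$ are left splitters of this part, so they lie in the core of $C$.

Suppose that $v$ is backward and $j<J$. The right splitters of $X$ include $(j+1)\delta+\{0,v\}$ if $\delta=m+1$, and $(j+1)\delta+\{1,v\}$ if $\delta=m$. In the same way, some part contains $K+\{0,1,v\}$. The distinct vertices $c'_0$ and $c'_{\ell(v)-1}$ are right splitters of this part, so they lie in the core of $C'$.
\end{proof}

\begin{lemma}\label{lem:sound}
The assignment defined above satisfies the formula.
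\end{lemma}

\begin{proof}
Suppose that it falsifies $F_s$. The last two clauses repeat the first two, so we may assume $s\le M-2$. Let $\theta$ be the first time at which one of the following happens:
\begin{enumerate}[(1)]
\item a part of some switch $H$ has span at least $m-1$, for the value $m$ of that switch;
\item the vertex of index $s$ of some clock lies in the core of that clock.
\end{enumerate}

At time $\theta$, every part of every switch has span at most $m$. Indeed, a part $X\subseteq H$ of larger span would have just been created, from two parts with fewer than $m$ vertices each. Then $X\ne H$, so by Corollary~\ref{cor:parts}(d) and symmetry we may assume that $X$ misses $A$. All of $[\min X-m,\min X-1]$ then lies in $L(X)$. So $L(X)$ had span at least $m-1$ at time $\theta-1$, a contradiction. Lemma~\ref{lem:wave} thus applies at time $\theta$.

Suppose that the merge at time $\theta$ takes place in a switch $H$. By Corollary~\ref{cor:parts}(a), the new part $X$ is an interval with at least $m$ vertices. Every such interval meets one of the seeds $j\delta+\{0,1\}$, and so $X$ contains that seed. As $|X|\ge|A|$, it also contains $j\delta+v$ for some $v\in\{\min A,\max A\}$. Since $\ell(v)\ge M-1$, Lemma~\ref{lem:wave} shows that the core of $C$ or of $C'$ contains a vertex of index at least $M-2\ge s$. So (2) already held at time $\theta-1$, a contradiction.

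Hence the merge at time $\theta$ adds some $c_{i+1,s}$ to its core. Consider the switch $H=H_i$. By Observation~\ref{obs:forward}, it has a forward vertex $v$ of label $s$. Both $K+1$ and $K+v$ are left splitters of the core $\{c'_0,\dots,c'_s\}$. They thus lie in one part, which contains the seed $\{K,K+1\}$. By Lemma~\ref{lem:wave}, $c_{i,s}$ is in the core of $C_i$ at time $\theta$. It was therefore already there at time $\theta-1$, a contradiction.
\end{proof}

Lemmas~\ref{lem:ring}, \ref{lem:complete}, and~\ref{lem:sound} prove Theorem~\ref{thm:two}.

\section{Larger widths}\label{sec:larger}

Pettersson and Sylvester~\cite{PS} showed that attaching a pendant vertex to every vertex raises a positive twin-width by at most one. The next lemma combines their argument with a blow-up that forces the increase.

\begin{lemma}\label{lem:lift}
Let $d\ge1$. Given a graph $G$, one can construct in polynomial time a graph $G^+$ such that $\tww(G^+)\le d+1$ if and only if $\tww(G)\le d$.
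\end{lemma}

\begin{proof}
Replace each vertex of $G$ by $d+3$ pairwise non-adjacent twins. Take three copies of the result, and add all edges between different copies. Call this graph $G'$. Obtain $G^+$ by attaching a pendant vertex to every vertex of $G'$.

Suppose that $\tww(G)\le d$. Contracting the twins, and then each copy in turn, gives a $d$-sequence of $G'$. We follow it in $G^+$, keeping the pendant vertices of each part together in one part. Before merging two parts, we merge their two sets of pendant vertices. A part of pendant vertices then has at most two red neighbours, and any other part has at most $d+1$. We end with two parts, which we merge.

Conversely, take a $(d+1)$-sequence of $G^+$. Let $\theta$ be the last time at which no part contains both a pendant vertex and a vertex of $G'$. The next merge puts some $u\in V(G')$ and some pendant vertex $p$ into one part. One of the three copies contains neither $u$ nor the neighbour of $p$. All its vertices split $\{u,p\}$. By Observation~\ref{obs:few}, this copy meets at most $d+2$ parts at time $\theta+1$. One of the two merged parts consists of pendant vertices, so the same holds at time $\theta$.

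For each $v\in V(G)$, two of the $d+3$ twins of $v$ in this copy thus share a part at time $\theta$. Let $\hat v$ be one of the first two such twins to do so. The set $\hat V=\{\hat v:v\in V(G)\}$ induces a copy of $G$. We claim that the sequence up to time $\theta$ restricts to a partial $d$-sequence on $\hat V$. Let $X$ be a part that meets $\hat V$, at a time at most $\theta$.

If $X$ is non-trivial, it is split by the pendant vertex of any of its vertices. So one of its red neighbours misses $\hat V$, and at most $d$ remain in the restriction.

If $X=\{\hat v\}$, then the $d+3$ twins of $v$ in this copy lie in distinct parts. Suppose that $\hat v$ splits $Y\cap\hat V$ for some part $Y$. Then so do all these twins, and $Y$ has at least $d+2$ red neighbours, which is impossible. So $X$ has no red neighbour in the restriction.

The restricted sequence ends with at most $d+2$ parts. Any further merge leaves at most $d+1$ parts, so we can complete it arbitrarily to a $d$-sequence.
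\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $d\ge0$ be a fixed integer. Deciding whether a graph has twin-width at most $d$ takes linear time if $d\le1$, and is NP-complete if $d\ge2$.
\end{theorem}

\begin{proof}
The cases $d=0$ and $d=1$ are proved in~\cite{CPS} and~\cite{one}. The others follow by induction from Theorem~\ref{thm:two} and Lemma~\ref{lem:lift}.
\end{proof}

\section{Approximation}\label{sec:approx}

In this section, we show that twin-width is also hard to approximate. The proof is independent of Sections~\ref{sec:rings}--\ref{sec:larger}.

A \emph{monotone circuit} $\Phi$ has input nodes, and AND and OR gates with two distinct children each. Let $\tau(\Phi)\ge1$ be the least number of inputs that must be true to make its output true. We use the following result, which holds already for monotone formulas.

\begin{theorem}[Dinur and Safra~\cite{DS}]\label{thm:DS}
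For every $\varepsilon>0$, it is NP-hard to approximate $\tau(\Phi)$ within a factor $2^{(\log n)^{1-\varepsilon}}$, where $n$ is the size of $\Phi$.
\end{theorem}

\begin{lemma}\label{lem:circuit}
Given a monotone circuit $\Phi$, one can construct in polynomial time a graph $G$ and an integer $W$ such that $\tau(\Phi)W/9\le\tww(G)\le4\tau(\Phi)W$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(\Phi)$. Let $n$ be the maximum of the number of nodes and a sufficiently large constant. Choose $Q=2^p$ with $n^4\le Q<2n^4$. Put $W=2n^2Q$ and $\Delta=nW$, so that $\Delta+1<Q^2$. The graph $G$ has the following vertices:
\begin{itemize}
\item $9n$ \emph{counters} $z_1,\dots,z_{9n}$;
\item for each input, $W$ \emph{groups} indexed by $\{1,2\}\times\mathbb F_2^p\times[n^2]$, each with $9n$ vertices;
\item for each node, including the inputs, $n$ \emph{cells}, each a copy of $\mathbb F_2^p\times\mathbb F_2^p$;
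\item a set $\Lambda$ of \emph{guards}, partitioned into sets $\Lambda_1,\dots,\Lambda_n$ of size $\Delta+3$.
\end{itemize}
To \emph{encode} a vertex in a list of $n$ sets is to give it a word in $\{0,1\}^n$, and to join it to all of the $t$-th set exactly when the $t$-th letter is $1$. As $n$ is large, there are enough words for all the encodings below. The edges of $G$ are the following.
\begin{itemize}
\item The $a$-th vertex of every group is adjacent to $z_a$.
\item The vertices of the groups are encoded in $\Lambda_1,\dots,\Lambda_n$. Two of them have the same word exactly when they lie in the same group.
\item A vertex $(u_1,u_2)$ of a cell of an input is adjacent to all of the group $(r,y,h)$ of that input when the inner product $\langle u_r,y\rangle$ equals $1$. Thus any two vertices of the cell are split by all vertices of at least $W/4$ groups.
\item The vertices of a cell of an AND gate are encoded by distinct words in the cells of the first child, and likewise in the cells of the second child.
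\item A vertex $(u_1,u_2)$ of a cell of an OR gate is encoded in the cells of the $r$-th child by an injective function of $u_r$, for $r\in\{1,2\}$.
\item The guards are encoded by distinct words in the cells of the output node.
\end{itemize}

We first prove the upper bound. To \emph{compress} an input, contract each of its groups and then each of its cells. To compress an AND gate whose children are compressed, contract each of its cells. To compress an OR gate whose $r$-th child is compressed, contract in each cell the $Q$ sets on which $u_{3-r}$ is constant. Sets are always contracted one at a time, by growing a single part.

Take $\tau$ inputs that make the output true, and proceed as follows.
\begin{enumerate}
\item Compress these inputs, and then the gates that they make true, children first.
\item Contract each $\Lambda_t$.
\item For each other input in turn, compress it and then merge its groups into one part.
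\item Compress the remaining gates, children first.
\end{enumerate}
A set in which vertices are encoded is never split by those vertices, and a group is split only by counters. It follows that, throughout, every splitter of a non-trivial part is a counter or lies in a non-trivial part. So red edges only involve counters and non-trivial parts. At any time, these number at most
\[
9n+\bigl((\tau+1)W+n\bigr)+n^2Q+n\ \le\ 4\tau W,
\]
where the terms count counters, parts made of group vertices, parts of cells, and parts of guards. At the end there are no other parts, so we can finish arbitrarily. Hence $\tww(G)\le4\tau W$.

For the lower bound, take a $d$-sequence of $G$. As $\tau\le n$, we may assume $d\le\Delta$. Consider the partition at the first time when two guards share a part. Each $\Lambda_t$ meets at least $\Delta+2$ parts. By Observation~\ref{obs:few}, no part meets two different groups.

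Call a node \emph{active} if one of its cells has two vertices in the same part. Suppose that two vertices in the same part are encoded by different words in the cells of a node. Then one of these cells meets at most $\Delta+1<Q^2$ parts, so the node is active. Consequently, the output is active, both children of an active AND gate are active, and some child of an active OR gate is active. The active inputs therefore make $\Phi$ true, and there are at least $\tau$ of them.

Call a vertex of a group \emph{paired} if its part contains another vertex of that group. For each active input, Observation~\ref{obs:few} gives at least $W/4$ of its groups that together meet at most $\Delta+1$ parts. These groups contain at least $9nW/4-(\Delta+1)\ge9nW/8$ paired vertices. Hence, for some $a\in[9n]$, there are at least $\tau W/8$ groups whose $a$-th vertex is paired. The parts containing these vertices are distinct. Each contains a neighbour and a non-neighbour of $z_a$, so it contains $z_a$ or is a red neighbour of the part of $z_a$. Thus $d+1\ge\tau W/8$, and $d\ge\tau W/9$ since $W\ge72$.
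\end{proof}

\begin{theorem}\label{thm:approx}
For every $\varepsilon>0$, it is NP-hard to approximate the twin-width of an $N$-vertex graph within a factor $2^{(\log N)^{1-\varepsilon}}$.
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1$. The graph of Lemma~\ref{lem:circuit} has $N=n^{O(1)}$ vertices. Such an approximation of its twin-width would approximate $\tau(\Phi)$ within a factor $36\cdot2^{(\log N)^{1-\varepsilon}}$. For large $n$, this is at most $2^{(\log n)^{1-\varepsilon/2}}$, so Theorem~\ref{thm:DS} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{one} J.~Ahn, H.~Jacob, N.~K\"ohler, C.~Paul, A.~Reinald, and S.~Wiederrecht. Twin-width one. In \emph{STACS}, 2025. arXiv:2501.00991.

\bibitem{BBD} P.~Berg\'e, \'E.~Bonnet, and H.~D\'epr\'es. Deciding twin-width at most 4 is NP-complete. In \emph{ICALP}, 18:1--18:20, 2022. arXiv:2112.08953.

\bibitem{sparse} B.~Bergougnoux, J.~Gajarsk\'y, G.~Gu\'spiel, P.~Hlin\v{e}n\'y, F.~Pokr\'yvka, and M.~Soko{\l}owski. Sparse graphs of twin-width 2 have bounded tree-width. In \emph{ISAAC}, 2023. arXiv:2307.01732.

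\bibitem{Bonnet} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem{BC} \'E.~Bonnet and Y.~Chang. Graphs of twin-width at most 2 have bounded mim-width. arXiv:2611.39623, 2026.

\bibitem{tww3} \'E.~Bonnet, C.~Geniet, E.~J.~Kim, S.~Thomass\'e, and R.~Watrigant. Twin-width III: Max Independent Set, Min Dominating Set, and Coloring. \emph{SIAM J. Comput.}, 53, 2024.

\bibitem{kernels} \'E.~Bonnet, E.~J.~Kim, A.~Reinald, S.~Thomass\'e, and R.~Watrigant. Twin-width and polynomial kernels. \emph{Algorithmica}, 84, 2022.

\bibitem{tww1} \'E.~Bonnet, E.~J.~Kim, S.~Thomass\'e, and R.~Watrigant. Twin-width I: tractable FO model checking. \emph{J. ACM}, 69(1), 2022.

\bibitem{CPS} D.~G.~Corneil, Y.~Perl, and L.~K.~Stewart. A linear recognition algorithm for cographs. \emph{SIAM J. Comput.}, 14(4):926--934, 1985.

\bibitem{DGGGW} T.~Depian, R.~Ganian, J.~Greilhuber, M.~Gr\"undel, and S.~Wietheger. A uniform algorithm for strict NP on bounded-treedepth graphs. arXiv:2610.06561, 2026.

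\bibitem{DS} I.~Dinur and S.~Safra. On the hardness of approximating label-cover. \emph{Inf. Process. Lett.}, 89(5):247--254, 2004.

\bibitem{HLPR} I.~Heinrich, M.~Lichter, K.~Pakhomenko, and S.~Ra{\ss}mann. Weisfeiler-Leman on graphs of small twin-width. In \emph{WG}, 2026. arXiv:2601.05892.

\bibitem{PS} W.~Pettersson and J.~Sylvester. Bounds on the twin-width of product graphs. arXiv:2202.11556, 2022.

\end{thebibliography}

\end{document}
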